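# Achronal hypersurfaces whose mean curvature is a measure: existence in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dirichlet problem for achronal hypersurfaces with singular prescribed mean curvature in a globally hyperbolic spacetime of dimension $m+1$. If $m=2$, the source can be any finite measure. If $m\ge3$, it can be any finite measure vanishing on $\mathscr H^{m-1}$-null sets, in particular any $L^1$ function, and the exponent $m-1$ is sharp. We also answer a question of Maniscalco and Mari on 4D spacetimes, and prove that the minimizer of the Born–Infeld energy is a weak solution for every integrable charge density.

## 1. Introduction

This paper concerns hypersurfaces with given boundary and given, possibly singular, mean curvature in a globally hyperbolic spacetime $(\overline M,\bar g)$ of dimension $m+1\ge 3$. For regular sources the problem was solved by Bartnik & Simon [BS], Gerhardt [G] and Bartnik [B1, B2]. Singular sources arise as charges in Born–Infeld electrostatics. For these, a limit of smooth solutions may become null somewhere, and it is then unclear whether it solves the equation.

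We adopt the framework of Maniscalco & Mari [MM]. A splitting time function $\tau$ gives
$$\overline M=\mathbb R\times S_0,\qquad \bar g=\alpha^2(-d\tau^2+\sigma_\tau),\qquad T=\alpha^{-1}\partial_\tau .$$
The boundary datum is a smooth, compact, connected, achronal spacelike hypersurface $\Sigma$. We identify it with its projection to $S_0$, call $\varphi$ its height function, and assume:

**Hypothesis (C).** The Cauchy development $D(\Sigma)$ has compact closure.

For a Lipschitz function $u$, let $F_u(x)=(u(x),x)$, let $\sigma_u$ be the metric $\sigma_{u(x)}(x)$, and write $\langle\,,\rangle_u$ and $|\cdot|_u$ for its product and norm. We call $u$ *weakly spacelike* if $|du|_u\le1$ a.e., and denote by $\mathscr Y$ the set of such functions on $\Sigma$ with $u=\varphi$ on $\partial\Sigma$. If $N_u$ is the future unit normal to the graph $M$, the *tilt function* is
$$w_u=-\bar g(T,N_u)=(1-|du|_u^2)^{-1/2}.$$
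A *light segment* is a nonconstant null geodesic segment contained in $M$, or its projection. We let $\mathscr S_u\subseteq\Sigma$ be the union of all light segments, endpoints included.

A *pair* $(\rho,X)$ consists of a continuous vector field $X$ on $\overline{D(\Sigma)}$ and a map $\rho$ from $\mathscr Y$ to the finite signed measures on $\Sigma$, continuous from the uniform to the weak\* topology. The problem is
$$H_u\,dV_{\sigma_u}=\rho(u)+\bar g(X,N_u)\,dV_{\sigma_u},\qquad u\in\mathscr Y. \tag{PMC}$$
As in [MM], $u$ is a *weak solution* if $w_u\in L^1_{\rm loc}(\mathring\Sigma)$ and, for all $\eta\in C^1_c(\mathring\Sigma)$,
$$\int\alpha^{m-1}w_u\langle du,d\eta\rangle_u\,dV_{\sigma_u}+\int\eta\alpha^m\,d\rho(u)=\int\eta\alpha^m\Big(\frac{\operatorname{div}_MT}{w_u}-\bar g(X,N_u)\Big)dV_{\sigma_u}.\tag{1.1}$$
Here $\operatorname{div}_MT=\operatorname{div}_{\bar g}T+\bar g(\overline\nabla_{N_u}T,N_u)$, and ambient quantities are evaluated on $M$. By mollification, $\eta\in\operatorname{Lip}_c(\mathring\Sigma)$ is also allowed.

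Extending work of Byeon, Ikoma, Malchiodi & Mari [BIMM] in Minkowski space $\mathbb L^{m+1}$, Theorem 1.6 of [MM] gives a weak solution without light segments when $m=2$ and $\rho$ is bounded in $L^2_{\rm loc}(\mathring\Sigma\setminus E)$, where $E$ is compact and $\mathscr H^1(E)=0$. Its authors ask whether the same holds for $m=3$. The flat case of this question is still listed as open in [M].

Recently, De Filippis & Mingione [DM] proved that, in $\mathbb L^{m+1}$, light segments of a variational solution cannot end where $\rho\in L^{m-1}_{\rm loc}$, with a sharp refinement in Lorentz spaces. They deduce weak solvability of the Dirichlet problem if also $\rho\in L^2_{\rm loc}$, and they solve the entire problem for admissible $\rho\in L^q(\mathbb R^m)$, $2\le q\le m$. To our knowledge, apart from symmetric data [BDP], all solvability results so far require $\rho$ to be locally $L^2$ off a small set.

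Our main theorem removes both the $L^2$ assumption and the restriction on the dimension.

**Theorem 1.1.** *Let $m\ge2$, assume (C), and let $(\rho,X)$ be any pair. There exists $u\in\mathscr Y$ with*
$$w_u\in L^1(\Sigma),\qquad \mathscr H^{m-1}(\mathscr S_u)=0,$$
*which is a weak solution to (PMC) provided that $|\rho(u)|(\mathscr S_u)=0$. Moreover:*

*(i) If $m=2$, then $u$ is a weak solution without light segments, with no further assumption on $\rho$.*

*(ii) If $m\ge3$ and each $\rho(v)$, $v\in\mathscr Y$, vanishes on $\mathscr H^{m-1}$-null sets, then $u$ is a weak solution.*

*(iii) Suppose that $\rho$ is valued and bounded in $L^q_{\rm loc}(U)$, with $U\subseteq\mathring\Sigma$ open and $2\le q<\infty$. Then $w_u\in L^q$ near each point of $U$ that is not interior to a light segment. If $q\ge m-1$, no maximal light segment ends in $U$. If $U=\mathring\Sigma$, then $\mathscr S_u$ is empty when $q\ge m-1$, and $\mathscr H^{m-q}(\mathscr S_u)=0$ otherwise.*

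Item (ii) covers all $L^1$ densities and all integrable surface charges, and allows the solution to contain light segments. The existence statements in (i) and (ii) appear to be new even in Minkowski space. They cannot be extended much further.

**Theorem 1.2.** *Let $m\ge3$, $\overline M=\mathbb L^{m+1}$ and $X=0$. In each of the following classes there is a finite measure $\rho$ such that, for a suitable $\Sigma$, (PMC) has no weak solution:*

*(i) measures vanishing on $\mathscr H^\beta$-null sets, for any given $0\le\beta<m-1$;*

*(ii) measures $\delta_{x_1}-\delta_{x_2}+f\,dx$ with $f\in L^1(\Sigma)\cap L^\infty_{\rm loc}(\Sigma\setminus\{x_1,x_2\})$.*

**Remark 1.3.** By Theorem 1.2(ii), the question in [MM] has a negative answer, already when $E$ consists of two points. When $E=\emptyset$ the answer is positive. Indeed, Theorem 1.1(iii) with $m=3$, $q=2$ gives a weak solution with no light segments and $w_u\in L^2_{\rm loc}$. Since our $u$ is a limit of the approximations of [MM], their second order estimate [MM, Corollary 5.7] and their higher regularity argument [MM, Section 6, Step 5], both dimension free, apply to it.

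**Remark 1.4.** In Minkowski space, [DM, Theorem 1.11] shows that $w_u\in L^q_{\rm loc}$ implies $\mathscr H^{m-q/2}(\mathscr S_u)=0$, and $\mathscr S_u=\emptyset$ if $q\ge m-1$. Proposition 5.1 below lowers the exponent to $m-q$, in any spacetime. For $\rho\in L^q$, the dimension bound $m-q$ was conjectured in [BIMM] for the closure of $\mathscr S_u$, and disproved for that set in [DM]. By (iii), it holds for $\mathscr S_u$ itself.

The $L^2$ assumption in earlier work comes from differentiating the equation. Our existence proof does not differentiate it, and tests it instead with functions built from the hypersurfaces parallel to $M$. The strategy is summarized in Section 4.

## 2. Preliminaries

### A spatially closed model

By (C), the set $\mathscr Y$ is compact in $C(\Sigma)$ [MM, Lemma 3.1]. Embed $\Sigma$ in its double $S$ and extend $\varphi$ smoothly. Keep $\sigma_t$ unchanged on $\Sigma$ for $t$ in an open interval containing the values of all $u\in\mathscr Y$, and extend it to a smooth family of metrics on $S$, independent of $t$ for large $|t|$. Enlarging $\sigma_t$ away from $\Sigma$, we may assume that $|d\varphi|_\varphi<1$ on $S$. We extend each $u\in\mathscr Y$ by $\varphi$.

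From now on, causal notions refer to the globally hyperbolic metric
$$h=-dt^2+\sigma_t\quad\text{on }\mathbb R\times S.$$
Null geodesics are conformally invariant, so light segments are unaffected. We fix a smooth volume measure $dV$ on $S$, which is understood when no measure is written.

If $u,v$ are weakly spacelike, then $|dv|_u^2\le|dv|_v^2+C_0|u-v|$ for a constant $C_0>0$ depending only on $h$. Expanding $|du-dv|^2_u$ gives an inequality that we use repeatedly:
$$2\langle du,du-dv\rangle_u\ \ge\ |du-dv|_u^2+w_v^{-2}-w_u^{-2}-C_0|u-v|.\tag{2.1}$$

### Causal curves

**Lemma 2.1.** *Let $u$ be weakly spacelike on $S$, with graph $M$. Let $c(t)=(t,x(t))$, $t_0\le t\le t_0+L$, be a causal curve starting on $M$. Then $z(t)=t-u(x(t))$ is non-negative and*
$$z(t_0+L)\ge\frac{e^{-CL}}{2L}\operatorname{length}_h(c)^2.\tag{2.2}$$
*If $c$ also ends on $M$, then it is a light segment.*

*Proof.* The function $u$ is 1-Lipschitz for $\sigma_u$, so almost everywhere
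$$z'\ge1-|\dot x|_{u}\ge1-|\dot x|_{\sigma_t}-C|z|\ge\tfrac12\big(1-|\dot x|^2_{\sigma_t}\big)-C|z|.$$
Hence $z\ge0$ and $e^{Ct}z$ is non-decreasing. Integration and the Cauchy–Schwarz inequality give (2.2). If $c$ ends on $M$, then $z\equiv0$. By (2.2) no timelike curve joins its endpoints, so $c$ is a null pregeodesic [O, Proposition 10.46]. ∎

All our statements have time-reversed versions, which we use freely. For $u\in\mathscr Y$, light segments lie over $\Sigma$. Each one meets $\partial\Sigma$ at most once, since otherwise Lemma 2.1 would produce a light segment in the spacelike graph of $\varphi$.

## 3. Approximation

The existence of smooth approximate solutions, which rests on Bartnik's gradient estimate [B1], is taken from [MM]. We write $w_j=w_{u_j}$, and so on.

**Proposition 3.1** ([MM, Propositions 3.3 and 5.1, and Step 1 of Section 6]). *Assume (C), and let $m\ge2$. For every pair $(\rho,X)$ there are smooth spacelike $u_j\in\mathscr Y$, smooth functions $\rho_j$ and smooth vector fields $X_j$ with $H_{u_j}=\rho_j+\bar g(X_j,N_j)$, such that:*

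- *$u_j\to u\in\mathscr Y$ and $X_j\to X$ uniformly, and $\rho_j\,dV_{\sigma_{u_j}}\overset*\rightharpoonup\rho(u)$;*
- *$\rho_j$ and $w_j$ are bounded in $L^1(\Sigma)$;*
- *if $\rho$ is valued and bounded in $L^q_{\rm loc}(U)$, $q<\infty$, then $\rho_j$ is bounded in $L^q_{\rm loc}(U)$.*

Little of the structure of the equation will matter. For an open set $\Omega\subseteq S$ and a signed measure $\mu$, consider the inequality
$$\Big|\int w_u\langle du,d\eta\rangle_u+\int\eta\,d\mu\Big|\le\Lambda\int|\eta|\,w_u\qquad\forall\,\eta\in\operatorname{Lip}_c(\Omega).\tag{3.1}$$

The functions $a_v=(\alpha\circ F_v)^{m-1}\,dV_{\sigma_v}/dV$, $v\in\mathscr Y$, are uniformly Lipschitz and uniformly positive. Also $|\operatorname{div}_{M_j}T|\le Cw_j^2$ and $|\bar g(X_j,N_j)|\le Cw_j$. Testing the equation of $u_j$, in the form (1.1), with $\eta/a_{u_j}$ shows that $u_j$ satisfies (3.1) in $\mathring\Sigma$, with $\Lambda$ independent of $j$ and
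$$\mu_j=\frac{(\alpha\circ F_{u_j})^m}{a_{u_j}}\rho_j\,dV_{\sigma_{u_j}}\ \overset*\rightharpoonup\ \mu=\frac{(\alpha\circ F_u)^m}{a_u}\rho(u).\tag{3.2}$$

The same computation with $\alpha\equiv1$ shows that, for smooth spacelike $v$, the mean curvature $H^h_v$ in the metric $h$ satisfies
$$|\mathcal Qv-H^h_v|\le Cw_v,\qquad\text{where }\ \mathcal Qv=\operatorname{div}_{dV}\big(w_v\operatorname{grad}_{\sigma_v}v\big).\tag{3.3}$$

## 4. Outline of the proof of Theorem 1.1

Almost everywhere convergence of $du_j$ is easy. The difficulty is to exclude concentration of $w_j$.

**Step 1.** *Size of the light set.* The tilt blows up at a definite rate near a light segment. Hence $w_u\in L^1$ forces $\mathscr H^{m-1}(\mathscr S_u)=0$.

**Step 2.** *Parallel hypersurfaces.* Let $\hat u_r$ be the height of the hypersurface at Lorentzian distance $r$ in the future of $M$. In Minkowski space,
$$\hat u_r(x)=\inf_y\Big\{u(y)+\sqrt{r^2+|x-y|^2}\Big\},$$
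and $\hat u_r-u=r/w_u$ when $u$ is affine. So $W_r=r/(\hat u_r-u)$ is a regularization of the tilt. We show that it does not concentrate as $r\to0$, and that $rW_r\to0$ boundedly outside $\mathscr S_u$.

**Step 3.** *Convergence of the tilt.* We test (3.1) with $r^2/(\hat u_r-u_j)$, average with respect to $dr/r$, and obtain $\limsup\int\eta w_j\le\int\eta w_u$ for suitable cut-offs $\eta$. The source enters only through $\int\eta\,rW_r\,d\mu$, which tends to zero if $\mu$ does not charge $\mathscr S_u$.

**Step 4.** *Higher integrability.* Item (iii) follows from a separate $L^q$ estimate.

## 5. Main estimates

### 5.1. Size of the light set

**Proposition 5.1.** *Let $u$ be weakly spacelike on $S$, and let $w_u\in L^q_{\rm loc}(U)$ with $U$ open and $1\le q\le m-1$. Then the union of the light segments meeting $U$ is $\mathscr H^{m-q}$-null. In particular, there are none if $q=m-1$.*

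*Proof.* Fix $t_0\in\mathbb R$, a small $a>0$ and a closed coordinate ball $B\subset U$. Let $Z$ be the set of $x\in B$ such that $u(x)=t_0$ and $F_u(x)$ lies on a light segment $c_x(t)=(t,\gamma_x(t))$, $|t-t_0|\le a$. Extend $c_x$ as a null geodesic to all $t$. It suffices to show that
$$\Gamma=\{\gamma_x(t):x\in Z,\ |t|\le\|u\|_\infty\}$$
is $\mathscr H^{m-q}$-null, since countably many such sets cover the union in question. The constants below do not depend on $x\in Z$.

Since $a$ is small, the future light cone of $c_x(t_0-a)$ and the past light cone of $c_x(t_0+a)$ are smooth near $F_u(x)$. Over a ball of uniform radius around $x$, they are graphs of functions $v$ and $v^-$ with uniformly bounded $C^3$ norms, and $|dv|_v=1$. By Lemma 2.1 we have $v^-\le u\le v$, with equality along $\gamma_x$. Therefore
$$0\le v-u\le v-v^-\le C\operatorname{dist}(\cdot,\gamma_x)^2.\tag{5.1}$$

The curve $\gamma_x$ is an integral curve of $\operatorname{grad}_{\sigma_v}v$. Choose uniformly bi-Lipschitz flow-box coordinates $(s,y)\in[-b,b]\times B_b^{m-1}$ centred at $x$, in which this field is $\partial_s$ and $\gamma_x=\{y=0\}$. We take $b$ so small that all boxes lie in a fixed compact subset of $U$. By (2.1),
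$$2\partial_s(v-u)\ge w_u^{-2}-C_0(v-u).$$
Integrating and using (5.1) gives $\int_{-b}^bw_u^{-2}ds\le C|y|^2$ for a.e. $y$. By Jensen's inequality, $\int_{-b}^bw_u^q\,ds\ge c|y|^{-q}$. So the tube $T_\epsilon(x)=\{|s|\le b,\ |y|\le\epsilon\}$ satisfies
$$\int_{T_\epsilon(x)}w_u^q\ge c\,\epsilon^{m-1-q}.\tag{5.2}$$

Next we separate the tubes, as one does for transport rays (cf. [CFM]). By (5.1), for $x\in Z$ and $\xi$ near $x$,
$$|u(\xi)-u(x)-du(x)(\xi-x)|\le C|\xi-x|^2.$$
Comparing these expansions at $x,x'\in Z$ on a ball of radius $2|x-x'|$ yields $|du(x)-du(x')|\le C|x-x'|$. Since $\dot\gamma_x(t_0)$ is the $\sigma_u$-gradient of $u$ at $x$, both $\gamma_x(t)$ and $\dot\gamma_x(t)$ are Lipschitz in $(x,t)$ for bounded $t$. If $b$ was chosen small enough, then
$$|\gamma_x(t)-\gamma_{x'}(t)|\ge\tfrac12|x-x'|\qquad\text{for }|t-t_0|\le b.$$
If $T_\epsilon(x)$ meets $T_\epsilon(x')$, then $|\gamma_x(t)-\gamma_{x'}(t')|\le C\epsilon$ for some $t,t'$ in this range. Applying $u$ gives $|t-t'|\le C\epsilon$, and hence $|x-x'|\le C_1\epsilon$.

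Take a maximal $2C_1\epsilon$-separated subset of $Z$, with $n_\epsilon$ points. Its tubes are disjoint, so their union $A_\epsilon$ satisfies
$$n_\epsilon\,\epsilon^{m-1-q}\le C\int_{A_\epsilon}w_u^q\le C.$$
Thus $A_\epsilon$ has volume at most $Cn_\epsilon\epsilon^{m-1}\le C\epsilon^q$. By absolute continuity of the integral, $n_\epsilon\epsilon^{m-1-q}\to0$. Finally, $\Gamma$ is covered by $Cn_\epsilon/\epsilon$ balls of radius $C\epsilon$, so $\mathscr H^{m-q}(\Gamma)=0$. ∎

### 5.2. Parallel hypersurfaces

Let $u$ be weakly spacelike on $S$, with graph $M$. In this subsection constants depend only on $h$, $dV$ and $\|u\|_\infty$. By global hyperbolicity, the time separation $\ell$ of $h$ is continuous and realized by geodesics, and the causal relation is closed [O, 14.19–14.22].

Set $\ell_M(p)=\max_{o\in M}\ell(o,p)$. This function is continuous, vanishes on and below $M$, and satisfies
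$$\ell_M(t+s,x)\ge\ell_M(t,x)+s\qquad\text{for }t\ge u(x),\ s\ge0.$$
So for $r>0$ the equation $\ell_M(\hat u_r(x),x)=r$ defines a function $\hat u_r(x)$, continuous in $(x,r)$. We put
$$z_r=\hat u_r-u\in(0,r],\qquad W_r=\frac r{z_r},\qquad \hat w_r=w_{\hat u_r}.$$

**Lemma 5.2.** *The function $\hat u_r(x)$ is locally Lipschitz in $(x,r)$ and weakly spacelike in $x$, and $\partial_r\hat u_r=1/\hat w_r$ for a.e. $(x,r)$. Moreover, for $0<r\le1$:*

*(a) $rW_r\le C$ everywhere, and $W_r\le C\hat w_r$, $\ r\hat w_r\le C$ almost everywhere;*

*(b) for every non-negative $\eta\in\operatorname{Lip}(S)$,*
$$-\int\hat w_r\langle d\hat u_r,d\eta\rangle_{\hat u_r}\le\frac Cr\int\eta;$$

*(c) if $x\notin\mathscr S_u$, then $rW_r(x)\to0$ as $r\to0$. If in addition $u$ is differentiable at $x$ and $w_u(x)<\infty$, then $\limsup_{r\to0}W_r(x)\le w_u(x)$.*

*Proof.* Fix $(x,r)$ and let $p=(\hat u_r(x),x)$. Let $c:[0,1]\to\mathbb R\times S$ be a timelike geodesic of length $r$ from a point $o\in M$ to $p$. Put $L=t(p)-t(o)$, so that $L\le C$ for $r\le1$. The geodesic equation $\ddot t=-\frac12\partial_t\sigma(\dot x,\dot x)$ gives $|\ddot t|\le C\dot t^2$, that is, $|d\ln\dot t/dt|\le C$. Hence
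$$C^{-1}L\le\dot t\le CL\quad\text{along }c,\tag{5.3}$$
and $\dot c$ stays in a fixed compact set.

We now use Calabi's support argument [C]. There is a uniform $\kappa>0$ such that, with $o'=c(1-\kappa)$, the vector $\kappa\dot c(1-\kappa)$ lies well inside a neighbourhood of the origin on which $\exp_{o'}$ is a diffeomorphism. So
$$G=-h(\exp_{o'}^{-1},\exp_{o'}^{-1})$$
is smooth near $p$, with uniformly bounded derivatives, and $G(p)=\kappa^2r^2$. By the reverse triangle inequality,
$$\ell_M\ge\tilde\ell:=(1-\kappa)r+\sqrt G\quad\text{near }p,\ \text{ with equality at }p.$$
By Gauss' lemma, $-\nabla^h\tilde\ell$ is a future unit timelike field, equal to $\dot c(1)/r$ at $p$. In particular $\partial_t\tilde\ell\ge1$. The equation $\tilde\ell(v,x')=r'$ thus defines a smooth function $v(x',r')\ge\hat u_{r'}(x')$, with equality at $(x,r)$. At that point
$$w_v=\frac1{\partial_rv}=\frac{\dot t(1)}r.\tag{5.4}$$

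The $C^2$ norms of these upper supports are uniformly bounded for $r$ in compact subsets of $(0,\infty)$. Hence $\hat u_r(x)$ is locally semiconcave, and so locally Lipschitz. Wherever its first derivatives exist they agree with those of $v$. This proves the first assertions.

(a) By (2.2), $z_r(x)\ge r^2/(CL)$, that is,
$$rW_r(x)\le CL.\tag{5.5}$$
By (5.3) and (5.4), $r\hat w_r$ is comparable to $L$ wherever $\hat u_r$ is differentiable. This gives (a).

(b) The level sets of $\tilde\ell$ have mean curvature $-\Box_h\tilde\ell$, and $\Box_hG=2\sqrt G\,\Box_h\tilde\ell-2$. So $|H_v^h(x)|\le C/r$, and $\mathcal Qv(x)\le C/r$ by (3.3).

In coordinates, $\mathcal Qv=A^{ik}(x,v,dv)\partial^2_{ik}v+B(x,v,dv)$, where $A>0$ and the coefficients are smooth for $|dv|_v<1$. By Alexandrov's theorem $\hat u_r$ is twice differentiable a.e., and at such points its Hessian is at most that of its support. Hence $\mathcal Q\hat u_r\le C/r$ pointwise a.e.

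By a partition of unity, assume that $\eta$ is supported in a chart, and let $v_\epsilon$ be the mollifications of $\hat u_r$ there. For small $\epsilon$ they are uniformly spacelike, because $\hat w_r\le C/r$, and their Hessians are bounded above. So $\mathcal Qv_\epsilon$ is bounded above independently of $\epsilon$, and it converges a.e. to $\mathcal Q\hat u_r$. Integrating $\eta\,\mathcal Qv_\epsilon$ by parts and applying Fatou's lemma gives (b).

(c) As $r\to0$, every limit point of $o$ lies in $M\cap J^-(F_u(x))$. If $x\notin\mathscr S_u$, this set is $\{F_u(x)\}$ by Lemma 2.1. So $L\to0$, and $rW_r(x)\to0$ by (5.5).

For the last claim, write $o=F_u(y)$ and use coordinates in which $\sigma_u(x)$ is Euclidean. Fix $\epsilon>0$ with $k=(|du(x)|+\epsilon)/(1-\epsilon)\in(0,1)$, and put $s=(1-\epsilon)|x-y|$. For small $r$, the geodesic $c$ stays where $\sigma_t$ is at least $(1-\epsilon)^2$ times the Euclidean metric, so $r^2\le L^2-s^2$. Also $L=z_r+u(x)-u(y)\le z_r+ks$. Therefore
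$$r^2\le(z_r+ks)^2-s^2\le\frac{z_r^2}{1-k^2}.$$
Let $r\to0$ and then $\epsilon\to0$. ∎

The next estimate says that $W_r$ does not concentrate. It requires no equation for $u$.

**Proposition 5.3.** *If $w=w_u\in L^1(S)$, then $\int W_r^3w^{-2}\le C\int w$ for $0<r\le1$. Consequently, $\int W_r^2/w$ is bounded, and for every bounded measurable $\eta\ge0$,*
$$\limsup_{r\to0}\int\eta\,\frac{W_r^2}{w}\le\int\eta\,w.\tag{5.6}$$

*Proof.* Apply Lemma 5.2(b) to the function $rW_r$, whose differential is $-W_r^2(d\hat u_r-du)$. By (2.1),
$$\int\hat w_rW_r^2\big(w^{-2}-\hat w_r^{-2}-C_0z_r\big)\le C\int W_r.$$
By Lemma 5.2(a), both $W_r^2/\hat w_r$ and $\hat w_rW_r^2z_r=r\hat w_rW_r$ are at most $CW_r$. Using $W_r\le C\hat w_r$ once more, and Hölder's inequality,
$$\int\frac{W_r^3}{w^2}\le C\int W_r\le C\Big(\int\frac{W_r^3}{w^2}\Big)^{1/3}\Big(\int w\Big)^{2/3}.$$
The left side is finite, so the first claim follows.

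For $K>1$, it follows that the integral of $W_r^2/w$ over $\{W_r>Kw\}$ is at most $CK^{-1}\int w$. On the complement, $W_r^2/w\le K^2w$. By Proposition 5.1 and Lemma 5.2(c), $\limsup W_r\le w$ a.e. Apply Fatou's lemma on the complement and let $K\to\infty$. ∎

### 5.3. Convergence of the tilt function

The following compactness theorem is the core of the paper.

**Theorem 5.4.** *Let $u_j$ be weakly spacelike on $S$, with $u_j\to u$ uniformly and $w_j$ bounded in $L^1(S)$. Suppose that $u_j$ satisfies (3.1) in $\Omega$, with a fixed $\Lambda$ and measures $\mu_j\overset*\rightharpoonup\mu$ in $C_c(\Omega)^*$.*

*(a) We have $du_j\to du$ in $L^2_{\rm loc}(\Omega)$.*

*(b) Assume that $w_u\in L^1(S)$ and $|\mu|(\mathscr S_u\cap\Omega)=0$. Let $\psi\in C^\infty(S)$ be spacelike, with $\{u>\psi\}\subseteq\Omega$. Then $w_j\to w_u$ in $L^1_{\rm loc}(\{u>\psi\})$. The same holds with $\{u<\psi\}$ in place of $\{u>\psi\}$.*

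*Proof.* (a) Let $0\le\zeta\in C_c^1(\Omega)$. Test (3.1) for $u_j$ with $\zeta(u_j-u_k)$. By (2.1),
$$\int\zeta w_j\big(|du_j-du_k|_{u_j}^2+w_k^{-2}-w_j^{-2}\big)\le C_\zeta\|u_j-u_k\|_\infty.$$
Add the inequality with $j$ and $k$ exchanged. Since $(w_j-w_k)(w_k^{-2}-w_j^{-2})\ge0$, the sequence $du_j$ is Cauchy in $L^2_{\rm loc}(\Omega)$.

(b) By time reversal it suffices to treat $\{u>\psi\}$. Write $w=w_u$.

*The cut-off.* Fix $\epsilon>0$ with $2\epsilon C_0\le\min w_\psi^{-2}$. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\epsilon]$ and to $1$ on $[2\epsilon,\infty)$. As in [B1, MM], an exponential weight will absorb the lower order terms. Set
$$\eta_j=e^{\lambda u_j}\chi(u_j-\psi),\qquad\eta=e^{\lambda u}\chi(u-\psi),\qquad\lambda=\Lambda+C_0/2.$$
Then $\eta_j\to\eta$ uniformly, and for large $j$ the supports lie in a fixed compact subset of $\Omega$. Where $\chi'(u_j-\psi)\ne0$, (2.1) gives $2w_j\langle du_j,du_j-d\psi\rangle_{u_j}\ge-1$. Since $w_j|du_j|^2_{u_j}\ge w_j-1$, we obtain
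$$w_j\langle du_j,d\eta_j\rangle_{u_j}\ge\lambda\eta_jw_j-C_\epsilon.\tag{5.7}$$

*The test function.* Let $\hat u_r$, $z_r$, $W_r$ be associated with the limit $u$, and fix $s\in(0,1)$. For $r\in[s,1]$ we have $z_r\ge s^2/C$. So for large $j$ the functions
$$W_{j,r}=\frac r{\hat u_r-u_j},\qquad f_{j,r}=rW_{j,r}$$
are positive and Lipschitz, and $W_{j,r}/W_r\to1$ uniformly on $S\times[s,1]$. Since $df_{j,r}=W_{j,r}^2(du_j-d\hat u_r)$, inequality (2.1) gives
$$2w_j\langle du_j,df_{j,r}\rangle_{u_j}\ge w_j\frac{W_{j,r}^2}{\hat w_r^2}-\frac{W_{j,r}^2}{w_j}-C_0f_{j,r}w_j.\tag{5.8}$$
Test (3.1) with $\eta_jf_{j,r}$ and use (5.7) and (5.8). By the choice of $\lambda$, the terms containing $\eta_jf_{j,r}w_j$ cancel, and we are left with
$$\int\eta_jw_j\frac{W_{j,r}^2}{\hat w_r^2}\le\int\eta_j\frac{W_{j,r}^2}{w_j}+2C_\epsilon\int f_{j,r}-2\int\eta_jf_{j,r}\,d\mu_j.\tag{5.9}$$
The right side is bounded uniformly in $j$ and $r\in[s,1]$. By (a), $1/w_j\to1/w$ locally in measure in $\Omega$. So, as $j\to\infty$, the right side converges to
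$$E(r)=\int\eta\frac{W_r^2}{w}+2C_\epsilon\int rW_r-2\int\eta\,rW_r\,d\mu.$$
By Lemma 5.2, $rW_r\to0$ boundedly at every point outside $\mathscr S_u$, and this set is negligible for both $dV$ and $|\mu|$. Together with Proposition 5.3, this shows that $E$ is bounded on $(0,1]$ and
$$\limsup_{r\to0}E(r)\le\int\eta w.\tag{5.10}$$

*Averaging in $r$.* Since $\partial_rz_r=1/\hat w_r$, we have $W_r/\hat w_r=r\,\partial_r\ln z_r$ for a.e. $(x,r)$. Use the inequality $a^2\ge2a-1$ and the bounds $z_s\le s$, $z_1\ge1/C$. For a.e. $x$ we get
$$\int_s^1\frac{W_r^2}{\hat w_r^2}\,\frac{dr}r\ \ge\ 2\ln\frac{z_1}{z_s}-|\ln s|\ \ge\ |\ln s|-C.$$
Integrating (5.9) against $dr/r$ over $[s,1]$ and letting $j\to\infty$, we find
$$\big(|\ln s|-C\big)\limsup_{j\to\infty}\int\eta w_j\le\int_s^1E(r)\,\frac{dr}r$$
for all small $s$. Divide by $|\ln s|$ and let $s\to0$. By (5.10),
$$\limsup_{j\to\infty}\int\eta w_j\le\int\eta w.$$
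Since $\eta w_j\to\eta w$ in measure, the lemmas of Fatou and Scheffé give convergence in $L^1$. As $\epsilon$ can be taken arbitrarily small, (b) follows. ∎

### 5.4. Higher integrability

This subsection is needed only for Theorem 1.1(iii). It gives an integral version of Bartnik's interior gradient estimate [B2]. Bounds of this type in Minkowski space appear in [DM, Theorem 1.7] and [M], and an analogue for transport densities in [DEP].

**Proposition 5.5.** *Let $q\ge2$, and let $\Theta$ be smooth with timelike gradient near a compact set $\mathcal C\subset\overline M$. Let $u$ be a smooth spacelike solution to $H=\rho+\bar g(X,N)$. Let $O\Subset\mathring\Sigma$ be open with $F_u(\overline O)\subseteq\mathcal C$, and suppose that $\theta=\Theta\circ F_u$ is positive in $O$ and zero on $\partial O$. Then*
$$\int_O\theta^{k-2}w_u^q\le C\int_O\theta^{k-2}\big(1+|\rho|^q\big),$$
*where $k\ge3$ and $C$ depend only on $q$, $\Theta$, $\mathcal C$, $\sup|X|$ and the ambient geometry.*

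*Proof.* We work with the metric $g$ induced by $\bar g$, and integrate over $O$ against $dV_g=\alpha^mw^{-1}dV_{\sigma_u}$ until the last display. Let $A=\overline\nabla N$ be the shape operator and $K=w+|H|$. The normal $N$ and all $g$-unit tangent vectors have size $O(w)$ in a fixed Riemannian metric. Since $\overline\nabla\Theta$ is timelike,
$$cw^2-C\le|\nabla\theta|^2\le Cw^2,\qquad|\Delta\theta|\le CwK.\tag{5.11}$$
From $T=T^\top+wN$, $|T^\top|\le w$ and the Codazzi equation,
$$\nabla w=-AT^\top+O(w^2),\qquad\nabla T^\top=-wA+O(w^2),\qquad\operatorname{div}A-dH=O(w^2).$$
So the field $Y=AT^\top-HT^\top$ satisfies
$$Y=-\nabla w+O(wK),\qquad\operatorname{div}Y=-w\big(|A|^2-H^2\big)+O\big(w^3+w^2|A|\big).$$
Integration by parts against a function $\phi\ge0$ vanishing outside $O$ gives
$$\int\phi w|A|^2+g(\nabla\phi,\nabla w)\le C\int\phi w\big(K^2+K|A|\big)+|\nabla\phi|\,wK.\tag{5.12}$$

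If $\kappa_1$ is the eigenvalue of $A$ of largest modulus, then
$$|A|^2\ge\kappa_1^2+\frac{(H-\kappa_1)^2}{m-1}\ge\Big(1+\frac1m\Big)\kappa_1^2-H^2,\qquad|\nabla\ln w|\le|\kappa_1|+Cw.$$
With $\delta=1/(4m)$, Young's inequality therefore yields
$$|A|^2-CK|A|\ge(1+2\delta)|\nabla\ln w|^2-C'K^2.\tag{5.13}$$

Let $p=q-1$ and
$$P=\int\theta^kw^p|\nabla\ln w|^2,\qquad Q=k^2\int\theta^{k-2}w^p|\nabla\theta|^2,$$
$$R=\int\theta^{k-2}w^pK^2,\qquad I=-\int w^pg(\nabla\theta^k,\nabla\ln w).$$
Until $k$ is fixed, constants do not depend on it. Taking $\phi=\theta^kw^{p-1}$ in (5.12), and using (5.11), (5.13) and Young's inequality, we obtain
$$(p+\delta)P\le I+CkR.$$
Since $2I\le2\sqrt{PQ}\le(p+\delta)P+Q/(p+\delta)$, it follows that
$$I\le\frac Q{p+\delta}+CkR.$$
On the other hand, integration by parts and (5.11) give
$$pI=\int w^p\Delta\theta^k\ge Q-CkR.$$
The last two inequalities imply $Q\le CkR$. Since $K\le C(w+|\rho|)$, this yields
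$$k\int\theta^{k-2}w^p(cw^2-C)\le C\int\theta^{k-2}w^p(w^2+\rho^2).$$
Fix $k$ large enough to absorb the term $w^{p+2}$. Returning to $dV$,
$$\int_O\theta^{k-2}w^q\,dV\le C\int_O\theta^{k-2}w^{q-2}(1+\rho^2)\,dV,$$
and Hölder's inequality concludes the proof. ∎

## 6. Proof of Theorem 1.1

Let $u_j\to u$ be as in Proposition 3.1, extended by $\varphi$ to $S$.

**Step 1: The limit and its light set.** By Section 3, Theorem 5.4 applies with $\Omega=\mathring\Sigma$. Up to a subsequence, $du_j\to du$ a.e. Fatou's lemma gives $w_u\in L^1(S)$. By Proposition 5.1, $\mathscr H^{m-1}(\mathscr S_u)=0$, and $\mathscr S_u=\emptyset$ if $m=2$.

**Step 2: Convergence of the tilt.** Assume that $|\rho(u)|(\mathscr S_u)=0$, which by Step 1 is automatic in cases (i) and (ii). By (3.2), also $|\mu|(\mathscr S_u)=0$.

Given $x_0\in\mathring\Sigma$, choose $0\le\zeta\in C_c^\infty(\mathring\Sigma)$ with $\zeta(x_0)>0$, so small in $C^1$ that $\varphi\pm\zeta$ are spacelike. The open sets $\{u>\varphi-\zeta\}$ and $\{u<\varphi+\zeta\}$ lie in $\mathring\Sigma$, and at least one contains $x_0$. Theorem 5.4(b) therefore gives
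$$w_j\to w_u\quad\text{in }L^1_{\rm loc}(\mathring\Sigma).$$

**Step 3: Passing to the limit.** Write (1.1) for $u_j$, $\rho_j$ and $X_j$. The term containing $\rho_j$ converges by Proposition 3.1. Every other integrand is the product of $w_j$ and a uniformly bounded, a.e. convergent function with support in $\operatorname{spt}\eta$. Indeed, $N_j/w_j$ and $w_j^{-2}\operatorname{div}_{M_j}T$ are bounded continuous functions of $(x,u_j,du_j)$. By Step 2 these terms converge too, so $u$ is a weak solution.

**Step 4: Proof of (iii).** Let $x_0\in U$ not be interior to a light segment, and put $p_0=F_u(x_0)$. By Lemma 2.1, a light segment arriving at $p_0$ and one leaving it would form a single light segment. So, up to time reversal, $J^+(p_0)\cap M=\{p_0\}$.

Choose a closed ball $B\subset U$ around $x_0$ such that $F_u(B)$ lies in a convex normal neighbourhood $\mathcal N$ of $p_0$ for $h$. Let $o=(u(x_0)-\epsilon,x_0)$. Since the causal relation is closed, $J^+(o)$ is disjoint from $F_u(\partial B)$ for small $\epsilon$. It is then also disjoint from $F_{u_j}(\partial B)$ for large $j$.

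On the chronological future $\mathcal I$ of $o$ in $\mathcal N$, the function
$$\Theta=-h(\exp_o^{-1},\exp_o^{-1})-\epsilon^2/2$$
has timelike gradient, and $\Theta(p_0)=\epsilon^2/2$. Consider the sets
$$O_j=\{x\in B:\ F_{u_j}(x)\in\mathcal I,\ \Theta(F_{u_j}(x))>0\}.$$
For large $j$, their closures avoid $\partial B$ and are mapped by $F_{u_j}$ into a fixed compact subset of $\mathcal I$. Also, $\Theta\circ F_{u_j}\ge\epsilon^2/4$ on a fixed neighbourhood of $x_0$. By Propositions 5.5 and 3.1, $w_j$ is bounded in $L^q$ there. By Fatou's lemma, $w_u\in L^q$ near $x_0$.

This applies to any endpoint in $U$ of a maximal light segment, because by Lemma 2.1 such a point is not interior to another one. If $q\ge m-1$, Proposition 5.1 shows that no such endpoint exists.

If $U=\mathring\Sigma$, every maximal light segment has an endpoint in $U$, by the observation after Lemma 2.1. So each one meets the open set where $w_u$ is locally $L^q$, and the last assertion follows from Proposition 5.1. ∎

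## Appendix A. Born–Infeld electrostatics

Through the reduction in [MM, Appendix A], Theorem 1.1 applies to the Dirichlet problem for Born–Infeld electrostatics in static spacetimes, now including the physical dimension $3+1$. Here we treat the entire problem in $\mathbb R^m$, $m\ge3$. Let
$$\mathcal X=\{v\in D^{1,2}(\mathbb R^m):|Dv|\le1\},\qquad I_\rho(v)=\int\Big(1-\sqrt{1-|Dv|^2}\Big)dx+\langle\rho,v\rangle.$$
Bonheure, d'Avenia & Pomponio [BDP] raised the problem of whether the minimizer of $I_\rho$ solves its Euler–Lagrange equation, and proved this for radial and for locally bounded charges.

**Theorem A.1.** *Let $\rho$ be a locally finite signed measure on $\mathbb R^m$ which is the sum of a finite measure and an element of $D^{1,2}(\mathbb R^m)^*$. If $\rho$ vanishes on $\mathscr H^{m-1}$-null sets, then the minimizer $u$ of $I_\rho$ in $\mathcal X$ satisfies $w_u\in L^1_{\rm loc}$ and $\operatorname{div}(w_uDu)=\rho$ in distributions. In particular, this holds for every $\rho\in L^1(\mathbb R^m)$.*

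*Proof.* By the Sobolev inequality and the Lipschitz bound, functions in $\mathcal X$ vanish at infinity and satisfy $\|v\|_\infty\le C\|Dv\|_2^{2/m}$. So $I_\rho$ is continuous, coercive and uniformly convex on $\mathcal X$ for the norm $\|Dv\|_2$. By truncation, compactly supported functions are dense in $\mathcal X$.

Let $u_j$ be the weak solution in $B_j$ with zero boundary values given by Theorem 1.1(ii), extended by zero. Since $w_j\in L^1(B_j)$, any Lipschitz function vanishing on $\partial B_j$ is an admissible test function. By convexity, $u_j$ minimizes $I_\rho$ among functions supported in $\overline B_j$. Hence $u_j$ is a minimizing sequence, and $u_j\to u$ in $D^{1,2}$ and uniformly. Testing with $u_j$ gives $\int w_j|Du_j|^2\le C$. So $w_j$ is bounded in $L^1_{\rm loc}$, and $w_u\in L^1_{\rm loc}$.

It remains to show that $w_j\to w_u$ in $L^1$ near any point $x_0$. By symmetry, assume $u(x_0)\ge0$. Take $R>|x_0|+4$ such that $|u_j|<1$ outside $B_R$ for large $j$. Choose smooth functions $\xi$ and $\psi$, with gradients of norm at most $1/2$, such that:

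- $\xi\le1$, $\ \xi=1$ near infinity, and $\xi<\inf_j\inf u_j$ on $B_R$;
- $\psi=1$ outside $B_R$, and $\psi(x_0)<0$.

The functions $\max\{u_j,\xi\}$ equal $u_j$ on $B_R$ and $1$ near infinity. They thus descend to a large flat torus, where their tilts are bounded in $L^1$. Their limit has integrable tilt, and exceeds $\psi$ at $x_0$ but nowhere outside $B_R$. Proposition 5.1 and Theorem 5.4, with $\Omega=B_R$, give the claim. ∎

## Appendix B. Proof of Theorem 1.2

We use the mechanism of [BIMM, Theorem 1.9]: adding suitably oriented opposite charges on the light segments of a solution destroys solvability. What is new is the choice of the solutions.

Write points of $\mathbb R^m$ as $(s,y)\in\mathbb R\times\mathbb R^{m-1}$. For small $a>0$, consider on the ball $B_{3a}$ the function
$$u(s,y)=s-v(s,y)-b(s),\qquad b(s)=\operatorname{sgn}(s)\,(|s|-a)_+^2.$$
We choose $v$, a compact set $A\subset\{|y|<a\}$ and a function $\delta(y)$ as follows.

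*Case (i).* Pick $k\in(0,m-2)$ with $k+1>\beta$, and let $A$ be a self-similar Cantor set of dimension $k$. Let $\delta$ be the regularized distance from $A$ [S, Chapter VI, Theorem 2]. It is smooth off $A$, comparable to $\operatorname{dist}(\cdot,A)$, and satisfies $|D\delta|+\delta|D^2\delta|\le C$, with dimensional constants. Set $v=s\,\delta^2$.

*Case (ii).* Let $A=\{0\}$, $\delta=|y|$ and $v=\frac12\kappa(s)|y|^2$, where
$$\kappa'=\kappa^2+\omega^{-2},\qquad\omega'=(m-2)\kappa\omega,\qquad\kappa(0)=0,\quad\omega(0)=1.\tag{B.1}$$
For related expansions along light lines, see [UY].

**The mean curvature is integrable.** In both cases $1/\delta\in L^1_{\rm loc}(\mathbb R^{m-1})$, the set $K=[-a,a]\times A$ is $\mathscr H^{m-1}$-null, and $u=s$ on $K$. Moreover $u\in C^{1,1}$ and, for small $a$,
$$|v_s|+|v_{ss}|\le C\delta^2,\quad|D_yv|+|D_yv_s|\le C\delta,\quad|D_y^2v|\le C,\quad2v_s-|D_yv|^2\ge c\,\delta^2.$$
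It follows that
$$w^{-2}=2(v_s+b')-(v_s+b')^2-|D_yv|^2$$
is comparable to $\delta^2+b'$. So $|Du|<1$ off $K$, and $w\le C/\delta$ is integrable. Also $|\partial_sw^{-2}|\le C(\delta^2+|b''|)$ and $|D_yw^{-2}|\le C\delta$, whence
$$|\partial_s(wu_s)|+|D_y(wD_yu)|\le C\big(\delta^{-1}+w^3|b''|\big).$$
The right side is integrable, because
$$\int w^3|b''|\,ds\le C\int_0^\infty(\delta^2+t)^{-3/2}dt\le\frac C\delta.$$
The field $wDu$ is locally Lipschitz off $K$, and almost every line parallel to a coordinate axis misses $K$. Therefore its distributional divergence is a function $f\in L^1$, locally bounded off $K$.

In case (ii), for $|s|<a$ we have $w^{-2}=\omega^{-2}|y|^2-\frac14(\kappa')^2|y|^4$. So $w=\omega|y|^{-1}\big(1+|y|^2e(s,|y|^2)\big)$ with $e$ smooth, and by (B.1),
$$f=\frac{\omega'-(m-2)\kappa\omega}{|y|}+O(|y|)=O(|y|).$$
Thus $f$ is locally bounded away from the two points $x_1=(-a,0)$ and $x_2=(a,0)$.

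**The boundary datum.** Let $\Omega=B_{2a}$, and let $\varphi$ be a mollification of $u$ at a small scale. Since $|Du|<1$ a.e., $\varphi$ is spacelike on $\overline\Omega$. Its graph $\Sigma$ is achronal and satisfies (C). Replace $u$ by $u+\zeta(\varphi-u)$, where $\zeta$ is a fixed cut-off equal to $1$ near $\partial\Omega$ and to $0$ near $K$. If the scale is small enough, the new $u$ belongs to $\mathscr Y$ and retains the above properties, with $f$ changed by a bounded function.

**Non-existence.** Let $\rho=f\,dx+\nu$, where
$$\nu=\big(\mathbf 1_{[-a,0]}-\mathbf 1_{[0,a]}\big)ds\otimes\mathscr H^k\llcorner A\ \ \text{in case (i)},\qquad\nu=\delta_{x_1}-\delta_{x_2}\ \ \text{in case (ii)}.$$
In case (i), $|\nu|$ gives mass at most $Cr^{k+1}$ to balls of radius $r$, so $\rho$ vanishes on $\mathscr H^\beta$-null sets.

Suppose that $\tilde u\in\mathscr Y$ is a weak solution with source $\rho$, and put $z=\tilde u-u$. As $\tilde u$ is 1-Lipschitz and $u=s$ on $K$, we have $z(-s,y)\ge z(s,y)$ for $0\le s\le a$ and $y\in A$. Hence $\int z\,d\nu\ge0$.

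Test the equations of $\tilde u$ and $u$ with $\operatorname{sgn}(z)(|z|-\epsilon)_+\in\operatorname{Lip}_c(\Omega)$, subtract, and let $\epsilon\to0$. By monotone convergence,
$$\int_\Omega\big(w_{\tilde u}D\tilde u-w_uDu\big)\cdot\big(D\tilde u-Du\big)\,dx=-\int z\,d\nu\le0.$$
The map $\xi\mapsto\xi/\sqrt{1-|\xi|^2}$ is strictly monotone, so $\tilde u=u$. This forces $\nu=0$, a contradiction. ∎
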